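\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem*{mainprime}{Theorem A$'$}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
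\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[$C^1$ actions of $p$-adic lattices]{$C^1$ actions of $p$-adic lattices:\\ exotic spheres and topological rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a higher rank $p$-adic lattice has a finite index subgroup that acts faithfully, by volume preserving $C^1$-diffeomorphisms, on an exotic sphere on which it has no infinite isometric action. This answers a question of Gonen Cohen. We also prove that the smooth structure is the only thing that can be exotic. If there are no rank one factors, every $C^1$ action with an invariant probability measure, in any dimension, is topologically conjugate to a smooth isometric action. The same holds for real lattices in the range of Zimmer's volume preserving conjecture.
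\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Zimmer conjectured that a lattice in a higher rank $p$-adic group can act smoothly on a compact manifold, preserving volume, only through a compact group. Gonen Cohen \cite{GC} showed that $C^1$ actions of these lattices are finite in dimensions below the rank. He asked whether a non-isometric $C^1$ action exists in any dimension, and expected that it does not \cite[\S1.2]{GC}. Lee and Miller \cite{LM} have since proved Zimmer's conjecture for actions with many derivatives. In this paper we show that non-isometric $C^1$ actions do exist, even on manifolds that have no infinite isometric action at all. We then classify up to topological conjugacy the $C^1$ actions that preserve a measure.

Unless we say otherwise, manifolds are smooth, connected and without boundary. By a \emph{$p$-adic group} we mean a product $G=\prod_{p\in S}\mathbb G_p(\Q_p)$, where $S$ is a finite set of primes and each $\mathbb G_p$ is a connected simple isotropic $\Q_p$-group. We write $\rank_S(G)$ for the sum of the ranks of the factors.

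\begin{main}\label{A}
Let $\Gamma$ be an irreducible lattice in a $p$-adic group $G$ with $\rank_S(G)\ge2$. There is a finite index subgroup $\Gamma'\le\Gamma$ such that, for every sufficiently large $n\equiv2\pmod 8$, some manifold $\Sigma$ homeomorphic to $S^n$ has the following properties.
\begin{itemize}
\item $\Gamma'$ acts faithfully on $\Sigma$ by $C^1$-diffeomorphisms. The action preserves a smooth volume form, and preserves no continuous Riemannian metric.
\item Every action of $\Gamma'$ by isometries of a smooth Riemannian metric on $\Sigma$ has finite image.
\end{itemize}
The group $\Gamma$ itself has a volume preserving $C^1$ action on a power of $\Sigma$ that preserves no continuous Riemannian metric.
\end{main}

If all factors of $G$ have rank at least $2$, it follows from \cite[Theorem 1.8]{LM} that every volume preserving $C^\infty$ action of $\Gamma'$ on $\Sigma$ is finite. So the class of manifolds on which a lattice has an infinite volume preserving action depends on the regularity.

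In Section~\ref{s:outline} we deduce Theorem~\ref{A} from the following statement. It also applies to torsion-free uniform real lattices with a compact Galois conjugate.

\begin{mainprime}
Let $\Gamma$ be an infinite subgroup of a compact Lie group. Suppose that $\Gamma$ acts freely and properly by isometries on a $\mathrm{CAT}(0)$ space $Y$, and that $\Gamma\backslash Y$ is a finite polyhedron. Then for every sufficiently large $n\equiv2\pmod8$ there is a homotopy $n$-sphere $\Sigma$ such that
\begin{itemize}
\item $\Gamma$ has a faithful $C^1$ action on $\Sigma$ that preserves a smooth volume form and no continuous Riemannian metric, and
\item no non-abelian compact connected Lie group acts smoothly and faithfully on $\Sigma$.
\end{itemize}
\end{mainprime}

These actions are topologically conjugate to linear actions on the standard sphere. Our second main result shows that something of this kind is unavoidable.

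\begin{main}\label{B}
Let $\Gamma$ be a discrete group with property (T), let $M$ be a compact manifold, and let $\alpha:\Gamma\to\Diff^1(M)$ be a homomorphism. Suppose that $\alpha(\Gamma)$ preserves a Borel probability measure $\nu$ and a $\nu$-measurable Riemannian metric. Then there are a compact smooth Riemannian manifold $N$ and a homeomorphism $h:N\to M$ such that
\[
h^{-1}\alpha(\Gamma)h\le\Isom(N).
\]
\end{main}

The measure may be singular and need not have full support. By Theorem~\ref{A}, one cannot require $N$ to be diffeomorphic to $M$. For lattices, the measurable metric is supplied by cocycle superrigidity. For a real Lie group $G$, let $n_G$ be the least dimension of a non-trivial real representation of its Lie algebra.

\begin{maincor}\label{C}
Let $\Gamma$ be a lattice in a group $G$ whose simple factors all have rank at least $2$. Let $M$ be a compact manifold, and let $\alpha:\Gamma\to\Diff^1(M)$ preserve a Borel probability measure. Suppose that either
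\begin{itemize}
\item $G$ is a $p$-adic group, and $\dim M$ is arbitrary, or
\item $G$ is a connected linear semisimple real Lie group, and $\dim M<n_G$.
\end{itemize}
Then $\alpha$ is topologically conjugate to a smooth isometric action.
\end{maincor}

\subsection{\normalfont\textit{Brief history}}
Zimmer \cite{Z91} showed that a volume preserving action of a Kazhdan group with a measurable invariant metric has discrete spectrum. The problem since then has been to improve the measurable metric. Brown, Fisher and Hurtado \cite{BFH} obtained invariant metrics for real lattices in low dimensions by proving uniform subexponential growth of derivatives and applying strong property (T). Brown, Damjanovi\'c and Zhang \cite{BDZ} adapted this to $C^1$ actions in dimensions up to the rank, and \cite{GC} carried their argument over to $p$-adic lattices.

The result closest to Theorem~\ref{B} is \cite[Theorem 1.4]{LM}. Under the same hypotheses it gives an invariant Riemannian metric, provided that the action is $C^r$ with $r\ge10\lfloor\dim M/4\rfloor+9$. That proof uses quasi-invariant measures on diffeomorphism groups, which is where the derivatives are needed. We take from \cite{LM} the plan of producing an open set of good points, and of using invariant measures on the flag bundle to show that this set has no boundary. Our construction of the open set is different, and in class $C^1$ one must also build a new smooth structure.

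We know of no earlier infinite action of a higher rank lattice by diffeomorphisms on a homotopy sphere without non-abelian Lie symmetry. For obstructions to actions of $\SL_n(\Z)$ on exotic tori, see \cite{BKKT}. The other sources of our arguments are indicated where they are used.

\subsection{\normalfont\textit{Low dimensions}}
The spheres in Theorem~\ref{A} have large dimension. The simplest case of the same construction gives examples in small dimension.

\begin{main}\label{D}
Let $\Gamma$ be a countably infinite group of isometries of a compact Riemannian manifold $L$ with $\dim L\ge2$. Then $\Gamma$ has a faithful $C^1$ action on $L\times S^1$ that preserves the Riemannian measure and no continuous Riemannian metric.
\end{main}

For example, let $\mathbb G$ be the special unitary group of the standard Hermitian form on $\Q(i)^3$. The group $\mathbb G(\Z[\frac1{5\cdot13\cdot17}])$ has $S$-rank $6$, and it acts non-isometrically on the $5$-manifold $\C\mathbb P^2\times S^1$. So does $\mathbb G(\Q)$. Hence the invariant metrics predicted for these groups in \cite[\S1.2, \S1.3]{GC} cannot be taken continuous when the action is only $C^1$.

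Similarly, for $n\ge3$ a uniform lattice in $\SL_n(\C)$ with a Galois conjugate in $\SU(n)$ acts non-isometrically on $\C\mathbb P^{n-1}\times S^1$, which has dimension $2n-1<n_G$. So Zimmer's volume preserving conjecture in class $C^1$ \cite[Conjecture 1.1(1)]{LM} is false if it asks for a continuous invariant metric. Corollary~\ref{C} says that it is true up to topological conjugacy.

\subsection{\normalfont\textit{Actions without an invariant measure}}
We do not know whether every $C^1$ action of a lattice in a simple $p$-adic group of higher rank preserves a probability measure. By Corollary~\ref{C}, this is the only remaining obstacle to classifying all $C^1$ actions of these lattices up to topological conjugacy. The other half of the question in \cite[\S1.2]{GC}, on the least dimension of an infinite action, is likewise left open here for actions with no invariant measure.

\section{Proof outline}\label{s:outline}

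We begin with the two reductions.

\begin{proof}[Proof of Theorem~\ref{A} assuming Theorem A$'$]
By Margulis' Arithmeticity Theorem \cite[Chapter IX]{Ma} (see \cite[\S3]{GC}), $\Gamma$ has a torsion-free normal subgroup $\Gamma'$ of finite index that embeds in a compact Lie group. It acts freely, properly and cocompactly on the product of the Bruhat--Tits buildings of the factors. So Theorem A$'$ applies to $\Gamma'$. The isometry group of a smooth metric on $\Sigma$ is a compact Lie group whose identity component is a torus. By the Normal Subgroup Theorem \cite[Chapter VIII]{Ma}, every virtually abelian quotient of $\Gamma'$ is finite.

Finally, $\Gamma$ acts on the space $\Sigma^{[\Gamma:\Gamma']}$ of $\Gamma'$-equivariant maps $\Gamma\to\Sigma$, and $\Gamma'$ acts there factor by factor. The action on $\Sigma$ constructed below has a fixed point. Hence the product contains an invariant copy of the $\Gamma'$-space $\Sigma$, and carries no invariant continuous metric.
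\end{proof}

\begin{proof}[Proof of Corollary~\ref{C} assuming Theorem~\ref{B}]
The lattice has property (T), and we may take the invariant measure to be ergodic. By cocycle superrigidity \cite[Theorem 1.4]{FM}, on a subgroup of finite index the derivative cocycle agrees, up to cohomology and a compact error, with a continuous representation of the simply connected cover of $G$ on $\R^{\dim M}$. In both cases this representation is trivial. So the subgroup preserves a measurable metric, and summing over its cosets gives one for $\Gamma$. This is the deduction used in \cite{LM}.
\end{proof}

The rest of the argument has four steps. The first proves Theorem A$'$. The other three are independent of it and prove Theorem~\ref{B}.

\subsection*{Step 1: Exotic diffeomorphisms that almost commute with $\Gamma$}
An orientation preserving diffeomorphism $F$ of $S^{n-1}$ defines a homotopy sphere $\Sigma_F=D^n\cup_FD^n$. If $F$ commuted with a linear action of $\Gamma$, then $\Gamma$ would act on $\Sigma_F$, but so would its closure. We instead deform $F$ so that it commutes with $\Gamma$ asymptotically. The Hitchin invariant is recalled in Section~\ref{s:topology}.

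\begin{prop}\label{p:isotopy}
Let $\Gamma$ be as in Theorem A$'$. For every sufficiently large $n\equiv2\pmod 8$ there are an embedding $\Gamma\le\SO(n)$ and smooth volume preserving diffeomorphisms $F_s$ of $S^{n-1}$, $s\in\R$, with the following properties.
\begin{enumerate}
\item $F_s=\id$ for $s\le0$, and $F_s=F_1$ for $s\ge1$.
\item $\Sigma_{F_1}$ has non-zero Hitchin invariant.
\item The formula $\beta(\gamma)(z,s)=(F_s\gamma F_s^{-1}z,s)$ defines a $C^1$ action on $S^{n-1}\times\R$. It preserves no continuous Riemannian metric on $S^{n-1}\times[0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem A$'$]
Write $S^n=D_-\cup(S^{n-1}\times[-1,3])\cup D_+$, with the linear action of $\SO(n)$. Choose an invariant volume form that is a product on the middle piece. Let $M_-=D_-\cup\{s<2\}$ and $M_+=\{s>1\}\cup D_+$. Let $\Gamma$ act linearly on $M_+$ and on $D_-$, and by $\beta$ on the rest of $M_-$.

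For $1<s<2$, glue $(z,s)\in M_+$ to $(F_1z,s)\in M_-$. The gluing map is smooth, equivariant and volume preserving, and the resulting manifold is $\Sigma_{F_1}$. The first assertion follows from (3). The second follows from (2) and Theorem~\ref{t:HLY} below.
\end{proof}

\subsection*{Step 2: Equicontinuity}
Now let $\Gamma$, $M$ and $\alpha$ be as in Theorem~\ref{B}. Put $d=\dim M\geq1$, and write $\gamma x$ for $\alpha(\gamma)x$. Fix a smooth embedding $M\subset\R^{2d+1}$, and give $M$ the induced Riemannian metric.

\begin{prop}\label{p:compact}
The closure $K$ of $\alpha(\Gamma)$ in $\Homeo(M)$ is compact.
\end{prop}

The proof is an induction on time for a random walk. If most orbits of $x$ have small distortion up to time $n$, the spectral gap forces an invariant measure to charge a small ball around $x$. Typical points of that ball have small distortion between times $n$ and $2n$, and $x$ stays close to them.

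\subsection*{Step 3: Flatness}
The elements of $K$ need not be differentiable. Equip $K$ with its Haar probability measure, let $\cH=L^2(K;\R^{2d+1})$, and define
\[
J:M\to\cH,\qquad (Jx)(k)=kx .
\]
This is a topological embedding. It is equivariant when $K$ acts on $\cH$ by right translation.

Call a compact set $X\subset\cH$ \emph{asymptotically flat} if for all $x\in X$ and $r>0$ there is an affine $d$-plane $A_{x,r}$ through $x$ with the following property. The set $X\cap B(x,r)$ lies within $o(r)$ of $A_{x,r}$, and $A_{x,r}\cap B(x,r)$ lies within $o(r)$ of $X$, uniformly in $x$ as $r\to0$.

\begin{prop}\label{p:flat}
The set $J(M)$ is asymptotically flat.
\end{prop}

\subsection*{Step 4: Equivariant smoothing}
The last ingredient is an equivariant form of Reifenberg's theorem \cite{Re}.

\begin{prop}\label{p:smooth}
Let a compact group $K$ act continuously by linear isometries on a real Hilbert space $\cH$. Let $X\subset\cH$ be compact, connected, invariant and asymptotically flat. Then there are an invariant compact smooth submanifold $N\subset\cH$ and an equivariant homeomorphism $N\to X$.
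\end{prop}

\begin{proof}[Proof of Theorem~\ref{B}]
By Propositions~\ref{p:compact} and \ref{p:flat}, we may apply Proposition~\ref{p:smooth} to $X=J(M)$. The group $K$ preserves the Riemannian metric that $\cH$ induces on $N$.
\end{proof}

\subsection*{Paper outline}
Section~\ref{s:topology} collects the topological input. Section~\ref{s:tower} contains the proofs of Proposition~\ref{p:isotopy} and Theorem~\ref{D}. Section~\ref{s:walks} sets up the random walk, which is used in Section~\ref{s:equi} to prove Proposition~\ref{p:compact}. Propositions~\ref{p:flat} and \ref{p:smooth} are proved in Section~\ref{s:flat}.

\section{Facts from differential topology}\label{s:topology}

\subsection{Hitchin spheres}
A homotopy $n$-sphere with $n\equiv2\pmod8$ has a Dirac index in $KO_n=\Z/2$. We call it the \emph{Hitchin invariant}.

\begin{theo}[Hitchin \cite{Hi}, Lawson--Yau \cite{LY}]\label{t:HLY}
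A homotopy sphere with non-zero Hitchin invariant has no metric of positive scalar curvature, and no faithful smooth action of a non-abelian compact connected Lie group.
\end{theo}

Let $\Diff_c(\R^k)$ be the group of compactly supported smooth diffeomorphisms. A class in $\pi_m\Diff_c(\R^k)$ is represented by a smooth family $(f^u)_{u\in\R^m}$ with $f^u=\id$ for large $u$. It gives the compactly supported diffeomorphism
\begin{equation}\label{e:gromoll}
(y,u)\mapsto(f^u(y),u)
\end{equation}
of $\R^{k+m}$. Placing this in a coordinate ball of $S^{k+m}$ defines a homotopy sphere of dimension $k+m+1$. This is the \emph{Gromoll map}.

\begin{theo}[Crowley--Schick \cite{CS}]\label{t:CS}
Let $k\ge7$ and $m\ge1$ with $k+m+1\equiv2\pmod8$. Then the Gromoll map sends some class in $\pi_m\Diff_c(\R^k)$ to a homotopy sphere with non-zero Hitchin invariant.
\end{theo}

The theorem is stated in \cite{CS} for $k=7$. The general case follows by treating $k-7$ of the parameters in \eqref{e:gromoll} as space variables. By Moser's argument \cite{Mo}, applied with parameters, every class in $\pi_m\Diff_c(\R^k)$ is represented by a family of volume preserving diffeomorphisms.

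\subsection{Flat bundles}

\begin{lem}\label{l:frame}
Let $\Gamma$ and $Y$ be as in Theorem A$'$. For some $l\ge5$ there are an embedding $\Gamma\le\SO(l)$ and a continuous map $b:Y\to\SO(l)$ with $b(\gamma x)=\gamma b(x)$.
\end{lem}

\begin{proof}
A faithful orthogonal representation of $\Gamma$ defines a flat bundle over the finite polyhedron $\Gamma\backslash Y$. Its rational Pontryagin classes vanish, so its class in $\widetilde{KO}(\Gamma\backslash Y)$ has finite order. A suitable multiple of the bundle is therefore stably trivial and has rank $l>\dim Y+4$. It is then trivial. An orthonormal frame is an equivariant map $b:Y\to\mathrm O(l)$. As $Y$ is connected, we may take $b$ to have values in $\SO(l)$, and then $\Gamma\le\SO(l)$.
\end{proof}

\section{Proof of Proposition~\ref{p:isotopy}: The tower construction}\label{s:tower}

\subsection{Slowly varying conjugacies}
We insert a small diffeomorphism at each point of a finite piece of an orbit, and let it vary slowly along the orbit. This is in the spirit of the approximation by conjugation method \cite{AK}. We need a version with parameters, for which the data are as follows.

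\begin{itemize}
\item A compact Lie group $H$ acting isometrically on a compact Riemannian $k$-manifold $L$, and a countably infinite subgroup $\Gamma\le H$.
\item A compact manifold $W$, possibly with boundary, and a principal $\Gamma$-covering $q:\tW\to W$.
\item A smooth map $b:\tW\to H$ with $b(\gamma x)=\gamma b(x)$, and a point $z_0\in L$ such that each $b(x)z_0$ has trivial stabiliser in $\Gamma$.
\item A compact Riemannian manifold $T$, possibly with boundary, and a smooth family $(f^\theta)_{\theta\in T}$ of volume preserving diffeomorphisms of $\R^k$ supported in $B(0,\frac12)$.
\item A smooth map $(s,x)\mapsto\theta_s(x)$ from $(0,1]\times\tW$ to $T$, independent of $s$ for $s\ge\frac34$.
\end{itemize}
We assume three properties.
\begin{enumerate}
\item[(T1)] For each $s_0>0$ there is a compact subset of the interior of $\tW$ outside which $f^{\theta_s(x)}=\id$ for all $s\ge s_0$.
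\item[(T2)] For each $\gamma\in\Gamma$, we have $\sup_x\dist(\theta_s(\gamma x),\theta_s(x))\to0$ as $s\to0$.
\item[(T3)] For some $x_0\in\tW$, the point $\theta_s(x_0)$ converges as $s\to0$ to some $\theta_*$ with $f^{\theta_*}\ne\id$.
\end{enumerate}

Fix a smooth embedding $\chi$ of the closed unit ball of $\R^k$ in $L$, with $\chi(0)=z_0$ and constant Jacobian. Let $0<\delta\le1$, and let $u$ be a diffeomorphism supported in $B(0,\frac12)$. Write $[u]_\delta$ for the diffeomorphism of $L$ that sends $\chi(\delta y)$ to $\chi(\delta u(y))$ for $|y|\le1$ and is the identity elsewhere. Given a positive function $\delta(s)$, define
\begin{equation}\label{e:tower}
F_{w,s}=\prod_{x\in q^{-1}(w)}b(x)\,[f^{\theta_s(x)}]_{\delta(s)}\,b(x)^{-1}\qquad(w\in W,\ 0<s\le1).
\end{equation}
Only finitely many factors are non-trivial, and $\delta$ will be so small that their supports are disjoint. Put $F_{w,s}=\id$ for $s\le0$, and $F_{w,s}=F_{w,1}$ for $s\ge1$. Each $F_{w,s}$ preserves the volume of $L$.

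\begin{lem}\label{l:tower}
For a suitable function $\delta$, the formula
\[
\beta(\gamma)(z,w,s)=(F_{w,s}\gamma F_{w,s}^{-1}z,\,w,\,s)
\]
defines a $C^1$ action on $L\times W\times\R$. It preserves no continuous Riemannian metric on $L\times W\times[0,1]$.
\end{lem}

\begin{proof}
For $j\ge0$, let $Q_j$ be a compact set given by (T1) for $s_0=2^{-j-1}$, enlarged to contain $x_0$. Choose $\gamma_j\in\Gamma$ with $\gamma_jx_0\notin Q_j$. Choose increasing finite sets $E_j\supset\{1,\gamma_j\}$ that exhaust $\Gamma$.

The points $b(x)z_0$, for $x$ in one fibre of $q$, are distinct. By compactness there is $\delta_j\in(0,2^{-j})$ such that:
\begin{itemize}
\item the balls $b(x)\chi(B(0,\delta_j))$, for $x\in E_jQ_j$ in any one fibre, are pairwise disjoint;
\item $\delta_j\|D\theta\|\le2^{-j}$ on $[2^{-j-1},1]\times Q_j$.
\end{itemize}
Take $\delta$ smooth, positive and non-decreasing on $(0,1]$, constant on $[\frac34,1]$, with $\delta(2^{-j})\le\delta_j$ for all $j$, and with $\delta'(s)\to0$ as $s\to0$. Such a function is obtained by integrating a sufficiently small smooth function that is positive exactly on $(0,\frac34)$. Then \eqref{e:tower} is well defined, and is smooth in all variables for $s>0$.

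Fix $\gamma$, and let $s\in[2^{-j-1},2^{-j}]$ with $j$ so large that $\gamma\in E_j$. By equivariance of $b$, the map $\gamma F_{w,s}\gamma^{-1}$ is given by \eqref{e:tower} with $\theta_s(\gamma^{-1}x)$ in place of $\theta_s(x)$. By disjointness,
\begin{equation}\label{e:comm}
F_{w,s}\gamma F_{w,s}^{-1}\gamma^{-1}=\prod_{x\in q^{-1}(w)}b(x)\,[u_{x,s}]_{\delta(s)}\,b(x)^{-1},
\qquad u_{x,s}=f^{\theta_s(x)}\circ\big(f^{\theta_s(\gamma^{-1}x)}\big)^{-1},
\end{equation}
and the supports of these factors are disjoint too. We estimate a single factor as $s\to0$, uniformly in $x$.

By (T2), $u_{x,s}\to\id$ in $C^1$. Hence $[u_{x,s}]_{\delta(s)}\to\id$ in $C^1$. The derivative of $\delta(s)u_{x,s}(y/\delta(s))$ with respect to $(x,s)$ is $O(2^{-j}+|\delta'(s)|)$. Finally, for a diffeomorphism $g$ of $L$ near the identity, the derivative of $b\mapsto bgb^{-1}z$ is bounded by a constant times the $C^1$ distance from $g$ to the identity. The derivative of the map $b$ is bounded, by equivariance.

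So \eqref{e:comm}, viewed as a map of $(z,w,s)$, tends to the identity together with all its first derivatives as $s\to0$. Its extension by the identity to $s\le0$ is therefore $C^1$. Hence $\beta(\gamma)$ is $C^1$, as is its inverse $\beta(\gamma^{-1})$.

Suppose now that $\beta$ preserves a continuous metric. Let $w=q(x_0)$, and let $g_s$ be the restriction of the metric to $L\times\{(w,s)\}$. Take $s=2^{-j}$, and write $F=F_{w,s}$ and $B=b(x_0)\chi(B(0,\delta(s)))$. Both $F^*g_s$ and $g_0$ are invariant under the original action of $\Gamma$ on $L$. On $\gamma_jB$ we have $F=\id$, so there $F^*g_s=g_s=(1+o(1))g_0$. By invariance, $F^*g_s=(1+o(1))g_0$ on $B$ as well.

Rescale $B$ to the unit ball and let $j\to\infty$. We find that $f^{\theta_*}$ preserves a constant inner product. Since it has compact support, it is the identity. This contradicts (T3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
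Take $H=\Isom(L)$. Let $W$ be a point, $\tW=\Gamma$, and $b$ the inclusion. The fixed set of a non-trivial isometry is nowhere dense, so some $z_0\in L$ has trivial stabiliser in $\Gamma$. Let $(f^\theta)_{\theta\in[0,1]}$ be a volume preserving flow supported in $B(0,\frac12)$, with $f^1\ne\id$.

Choose a proper length function $|\cdot|$ on $\Gamma$. Choose a smooth $\psi:[0,\infty)\to[0,1]$ with $\psi(0)=1$ that vanishes on $[\frac12,\infty)$. Then $\theta_s(x)=\psi(s(1+|x|))$ satisfies (T1)--(T3). The action $\beta$ is the product action for $s\le0$ and for $s\ge\frac12$, so we may identify $s=-1$ with $s=1$.
\end{proof}

\subsection{Almost invariant maps of degree one}
To change the smooth structure we need $\theta_s$ to be topologically non-trivial. We obtain this by shrinking along geodesics, a device familiar from the work of Gromov--Lawson \cite{GL} and Kasparov \cite{Ka}.

Let $\Gamma$ and $Y$ be as in Theorem A$'$, and let $m\ge2\dim Y+1$. Embed $\Gamma\backslash Y$ piecewise linearly in $\R^m$, and let $W\subset\R^m$ be a smooth regular neighbourhood. Its universal cover $\tW$ contains $Y$, and there is an equivariant retraction $c:\tW\to Y$. Give $\tW$ the flat metric. Choose $\tau>0$ so that closed $\tau$-balls centred on $Y$ lie in the interior and project isometrically to Euclidean balls. Fix $x_0\in Y$.

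Let $(f^\theta)_{\theta\in S^m}$ be a smooth family as above, equal to the identity near a base point $*$, and with $f^{\theta_*}\ne\id$ for some $\theta_*$. Choose a smooth map $\psi:\R^m\to S^m$ of degree one, with $\psi(0)=\theta_*$ and $\psi=*$ outside $B(0,\tau/2)$. For $x\in\tW$ and $y\in Y$ put
\[
\vartheta(x,y)=\begin{cases}\psi(q(x)-q(y))&\text{if }\dist_{\tW}(x,y)<\tau,\\ *&\text{otherwise.}\end{cases}
\]

\begin{lem}\label{l:theta}
There is a smooth family $\theta_s:\tW\to S^m$ that satisfies \textup{(T1)--(T3)}, with $\theta_s=\vartheta(\cdot,x_0)$ for $s\ge\frac34$.
\end{lem}

\begin{proof}
The map $\vartheta$ is continuous and $\Gamma$-invariant, and it equals $*$ outside a $\Gamma$-cocompact set. So it is uniformly continuous in $y$ for the $\mathrm{CAT}(0)$ metric $d_Y$. Moreover there is $C$ such that $d_Y(c(x),y)\le C$ whenever $\vartheta(x,y)\ne*$.

Let $t=\min(1,2s)$. Let $y_s(x)$ be the point of the geodesic $[c(x),x_0]$ at distance $t\,d_Y(c(x),x_0)$ from $c(x)$, and put
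\[
\theta^0_s(x)=\vartheta(x,y_s(x)).
\]
This is continuous in $(s,x)$. It equals $\vartheta(x,x_0)$ for $s\ge\frac12$, and $\theta^0_s(x_0)=\theta_*$. If $\theta^0_s(x)\ne*$, then $x$ is within $\tau$ of $Y$ and $d_Y(c(x),x_0)\le C/t$. This gives (T1).

Next, $\theta^0_s(\gamma^{-1}x)=\vartheta(x,y')$, where $y'$ divides $[c(x),\gamma x_0]$ in the same ratio $t$. By the $\mathrm{CAT}(0)$ inequality,
\[
d_Y(y',y_s(x))\le t\,d_Y(x_0,\gamma x_0).
\]
This gives (T2).

Finally, choose $\eta>0$ with $f^\theta=\id$ on the $\eta$-ball around $*$. By Whitney approximation there is a smooth $\theta$ with $\dist(\theta_s(x),\theta_s^0(x))<\eta s$ that agrees with $\theta^0$ for $s\ge\frac34$. It retains (T1)--(T3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:isotopy}]
Let $\Gamma\le H=\SO(l)$ be as in Lemma~\ref{l:frame}, and put $k=\dim H\ge10$. Let $n\equiv2\pmod 8$ be so large that $n\ge l^2$ and $m:=n-1-k\ge2\dim Y+1$.

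Let $H$ act on $\R^n=\mathrm{Mat}_{l\times l}(\R)\oplus\R^{n-l^2}$ by left multiplication on the first summand. It has a free orbit on $S^{n-1}$. A tubular neighbourhood of this orbit is equivariantly diffeomorphic to $H\times\R^m$. In these coordinates the round volume is the product of Haar measure and a density on $\R^m$.

By Theorem~\ref{t:CS}, choose a volume preserving family $(f^\theta)_{\theta\in S^m}$ whose Gromoll image has non-zero Hitchin invariant. We may assume that it is supported in $B(0,\frac12)$ and is the identity near $*$. Take $W\subset\R^m$ and $\theta_s$ as in Lemma~\ref{l:theta}. Compose the map from Lemma~\ref{l:frame} with $c$, and smooth it equivariantly to get $b:\tW\to H$.

Apply Lemma~\ref{l:tower} with $L=H$ and $z_0=1$. Define $F_s(z,w)=(F_{w,s}z,w)$ on $H\times W$, and extend it by the identity to $S^{n-1}$. By (T1) the extension is smooth for $s>0$, and the estimates in the proof of Lemma~\ref{l:tower} are unaffected. This proves (1) and (3).

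For $s=1$, the product \eqref{e:tower} has at most one non-trivial factor. For $|u|<\tau$, let $x(u)$ be the lift of $q(x_0)+u$ near $x_0$. Consider the chart
\[
(y,u)\mapsto\big(b(x(u))\chi(\delta(1)y),\ q(x_0)+u\big).
\]
The diffeomorphism $F_1$ is supported in this chart, where it is $(y,u)\mapsto(f^{\psi(u)}(y),u)$. Since $\psi$ has degree one, $\Sigma_{F_1}$ is the Gromoll image of our family, up to orientation. This proves (2).
\end{proof}

\section{Random walks on Kazhdan groups}\label{s:walks}

From now on we are in the setting of Theorem~\ref{B}. For a unitary representation $\pi$ of $\Gamma$, we write $P$ for the orthogonal projection onto the invariant vectors. Put
\[
\ell(\gamma,x)=\log\max\big(\|D_x\gamma\|,\|(D_x\gamma)^{-1}\|\big)\ge0 .
\]
This function is continuous in $x$, and $\ell(\gamma\gamma',x)\le\ell(\gamma,\gamma'x)+\ell(\gamma',x)$.

\subsection{Choice of the random walk}
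Let $\cI$ be the set of projections to $M$ of $\Gamma$-invariant probability measures on the bundle of full flags in $TM$. It is weak-$*$ compact. It is non-empty, because a measurable invariant metric gives an equivariant family of measures on flags. If $\nu\in\cI$ and $\nu'\ll\nu$ is an invariant probability measure, then $\nu'\in\cI$, since the density is invariant.

\begin{lem}\label{l:walk}
There are a finitely supported symmetric probability measure $\mu$ on $\Gamma$, numbers $\eps,r_0>0$, and a continuous function $\varphi:\supp\mu\times M\to[0,\infty)$ with the following properties. Put $\kappa=100d\eps$ and $\rho=\min(\dist_M,r_0)$.
\begin{enumerate}
\item[(a)] $\|\pi(\mu)-P\|\le e^{-\kappa}$ for every unitary representation $\pi$.
\item[(b)] $\iint\varphi\,d\mu\,d\nu\le\eps$ for every $\nu\in\cI$.
\item[(c)] For $\gamma\in\supp\mu$ and $x\ne y$ we have $|\log\rho(\gamma x,\gamma y)-\log\rho(x,y)|\le\varphi(\gamma,x)$. Also, $\ell(\gamma,y)\le\varphi(\gamma,x)$ whenever $\rho(x,y)<r_0$.
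\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu_0$ be uniform on a finite symmetric generating set containing $1$. By property (T) there is $\kappa_0>0$ with $\|\pi(\mu_0)-P\|\le e^{-\kappa_0}$ for all $\pi$. For $\nu\in\cI$ put $\Lambda_n(\nu)=\frac1n\iint\ell\,d\mu_0^{*n}d\nu$.

We claim that $\Lambda_n(\nu)\to0$. It suffices to treat the projection of an ergodic measure on the flag bundle. Over that measure the derivative cocycle is upper triangular. A cocycle from an ergodic probability preserving action of a Kazhdan group to an amenable group is cohomologous to one with values in a compact subgroup \cite[Theorem 9.1.1]{Z84}. So there is a finite measurable function $u$ on flags with $\ell(\gamma,x)\le u(\hat x)+u(\gamma\hat x)$ for almost every flag $\hat x$, where $x$ is its base point. The uniformly bounded integrands $\ell/n$ therefore tend to $0$ in probability, which proves the claim.

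The functions $\Lambda_n$ are continuous, and $\Lambda_{2n}\le\Lambda_n$. By Dini's theorem, $\Lambda_n\le\kappa_0/(200d)$ on all of $\cI$ for some $n$. Put $\mu=\mu_0^{*n}$, $\kappa=n\kappa_0$, $\eps=\kappa/(100d)$ and $\varphi=\ell+\eps/2$. Then (a) and (b) hold.

Since the action is $C^1$, for small $r_0$ the inequalities in (c) hold with $\dist_M$ in place of $\rho$ whenever $\dist_M(x,y)\le r_0$. As balls are connected, $\gamma B(x,r_0)$ then contains $B(\gamma x,e^{-\varphi(\gamma,x)}r_0)$. This gives (c) for all pairs.
\end{proof}

Let $s_1,s_2,\dots$ be independent with law $\mu$. Put
\[
g_n=s_n\cdots s_1,\qquad S_n(x)=\sum_{j=0}^{n-1}\varphi(s_{j+1},g_jx).
\]
The sums $S_n(x)$ are non-decreasing in $n$. By (c),
\begin{equation}\label{e:distort}
e^{-S_n(x)}\rho(x,y)\le\rho(g_jx,g_jy)\le e^{S_n(x)}\rho(x,y)\qquad(j\le n).
\end{equation}
Below, constants $C$ and the meaning of ``large'' depend only on the action and on the choices just made.

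\subsection{Ergodic averages}
Let $\Gamma$ preserve a probability space $(Z,\lambda)$, and let $f:\supp\mu\times Z\to[-1,1]$ be measurable. Put
\[
f_j(z)=f(s_{j+1},g_jz),\qquad \bar f=P\!\int f(s,\cdot)\,d\mu(s),\qquad a_nf=\frac1n\sum_{j=n}^{2n-1}f_j .
\]

\begin{lem}\label{l:average}
We have $\int\EE\,|\frac1n\sum_{j<n}f_j-\bar f|^2\,d\lambda\le C/n$. If $\lambda(E)\ge e^{-\kappa n}$, then also
\[
\frac1{\lambda(E)}\int_E\EE\,|a_nf-\bar f|^2\,d\lambda\le\frac Cn .
\]
\end{lem}

\begin{proof}
For $i<j$, condition on $s_1,\dots,s_{i+1}$ and use Lemma~\ref{l:walk}(a). This gives
\[
\Big|\int\EE\,(f_i-\bar f)(f_j-\bar f)\,d\lambda\Big|\le4e^{-\kappa(j-i-1)},
\]
and the first inequality follows.

Let $\Psi(z)\le4$ be the integrand in that inequality. If $z$ is uniform in $E$, then $g_nz$ has density $\pi(\mu)^n1_E/\lambda(E)$. In $L^2(\lambda)$ this is within $e^{-\kappa n/2}$ of the invariant density $u=P1_E/\lambda(E)$. Since $\bar f$ is invariant, the left side of the second inequality is at most $\int\Psi u\,d\lambda+4e^{-\kappa n/2}$. Now apply the first inequality to the invariant measure $u\lambda$, for which $\bar f$ is unchanged.
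\end{proof}

Lemma~\ref{l:walk}(b) applies to the normalised restriction of $\nu\in\cI$ to any invariant set of positive measure. Therefore
\begin{equation}\label{e:phibar}
\bar\varphi\le\eps\quad\nu\text{-almost everywhere, for every }\nu\in\cI .
\end{equation}

\section{Proof of Proposition~\ref{p:compact}: Equicontinuity}\label{s:equi}

Consider the open sets
\[
U_n=\{x\in M:\PP(S_n(x)<3\eps n)>0.99\},\qquad B_n(x)=B(x,e^{-10\eps n}).
\]
By Lemma~\ref{l:average} and \eqref{e:phibar},
\begin{equation}\label{e:full}
\nu(U_n)\to1\quad\text{for every }\nu\in\cI .
\end{equation}

\subsection{An invariant measure that charges small balls}
We obtain an invariant measure from an invariant half-density, as in \cite{KLZ}.

\begin{lem}\label{l:mass}
There is $m\in\cI$ with the following property. If $n$ is large and $\PP(S_n(x)\le3\eps n)\ge\frac12$, then $m(B_n(x))\ge e^{-20d\eps n}$.
\end{lem}

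\begin{proof}
The map $(y,v)\mapsto(\gamma y,D_y\gamma\,v)$ of $TM$ has Jacobian $|\det D_y\gamma|^2$. Let $\pi$ be the associated unitary representation on $L^2(TM)$, and let $\xi$ be the indicator of the unit ball bundle. Then $(P\xi)^2\,dy\,dv$ is a finite invariant measure. Let $m_0$ be its projection to $M$.

Let $E=\{(y,v):y\in B_n(x),\ |v|\le e^{-3\eps n}\}$, so that $\|1_E\|_2^2\ge C^{-1}e^{-13d\eps n}$. Suppose that $S_n(x)\le3\eps n$ and $y\in B_n(x)$. By \eqref{e:distort}, $\rho(g_jx,g_jy)<r_0$ for $j\le n$. So $\ell(g_n,y)\le3\eps n$ by Lemma~\ref{l:walk}(c). Hence $g_n$ maps $E$ into the unit ball bundle, with $|\det D_yg_n|\ge e^{-3d\eps n}$. It follows that
\[
\tfrac12e^{-3d\eps n}\|1_E\|_2^2\le\langle\pi(\mu)^n1_E,\xi\rangle\le\|1_E\|_2\big(m_0(B_n(x))^{1/2}+e^{-\kappa n}\|\xi\|_2\big).
\]
For large $n$ this gives $m_0(B_n(x))\ge C^{-1}e^{-19d\eps n}$.

By \eqref{e:full} the hypothesis is satisfied by some $x$ and some large $n$, so $m_0\ne0$. Let $m$ be its normalisation. The conditional measures of $(P\xi)^2\,dy\,dv$ on the tangent spaces are equivariant and absolutely continuous. So $d$ independent samples almost surely form a basis, and they define a random flag whose law is invariant. Hence $m\in\cI$.
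\end{proof}

\subsection{Induction on time}
Fix a large $n_0$, and put $U=U_{n_0}$ and $n_j=2^jn_0$. Let $A(x)$ be the event that $S_{n_j}(x)\le3\eps n_j$ for all $j\ge0$.

\begin{lem}\label{l:forever}
If $x\in U$, then $\PP(A(x))\ge0.9$, and $m(B_{n_j}(x))\ge e^{-20d\eps n_j}$ for all $j$. In particular $U\subset\supp m$.
\end{lem}

\begin{proof}
Let $A_j$ be the event that $S_{n_i}(x)\le3\eps n_i$ for all $i\le j$. We show that
\[
\PP(A_j)\ge\tfrac12\quad\Longrightarrow\quad\PP(A_{j+1})\ge\PP(A_j)-C/n_j .
\]
Since $\PP(A_0)>0.99$ and $n_0$ is large, this and Lemma~\ref{l:mass} prove the lemma.

Put $n=n_j$. By Lemma~\ref{l:mass}, $m(B_n(x))\ge e^{-\kappa n}$. By Lemma~\ref{l:average}, \eqref{e:phibar} and Chebyshev's inequality, there is $y\in B_n(x)$ such that
\begin{equation}\label{e:guide}
S_{2n}(y)-S_n(y)\le2\eps n
\end{equation}
with probability at least $1-C/n$.

Suppose that both $A_j$ and \eqref{e:guide} hold. We check by induction that $S_i(x)\le6\eps n$ for $n\le i\le2n$. This is true for $i=n$. Suppose that it is true for some $i<2n$. Then $\rho(g_tx,g_ty)\le e^{-4\eps n}$ for $t\le i$, by \eqref{e:distort}. As $n$ is large, $\varphi(s_{t+1},g_tx)\le\varphi(s_{t+1},g_ty)+\eps$ for these $t$. Therefore
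\[
S_{i+1}(x)\le S_n(x)+\big(S_{2n}(y)-S_n(y)\big)+\eps n\le6\eps n .
\]
So $A_{j+1}$ holds.
\end{proof}

The next lemma passes from random elements of $\Gamma$ to all elements.

\begin{lem}\label{l:pairs}
Let $n=n_j$ and $\gamma\in\Gamma$. Suppose that $x,y,\gamma x,\gamma y\in U$ and $\rho(x,y)<e^{-14\eps n}$. Then $\rho(\gamma x,\gamma y)\le e^{-\eps n}$.
\end{lem}

\begin{proof}
We apply Lemma~\ref{l:average} on $(M\times M,m\times m)$ to the function $f=\min(1,e^{7\eps n}\rho)$.

Let $x,y\in U$ be arbitrary, and let $t=n_i\ge n$. By Lemma~\ref{l:forever}, the set $B_{2t}(x)\times B_{2t}(y)$ has measure at least $e^{-80d\eps t}\ge e^{-\kappa t}$. Applying Lemma~\ref{l:average} at the times $t$ and $2t$, we find a pair $(x',y')$ in this set with
\[
\PP\big(|a_tf(x',y')-a_{2t}f(x',y')|>t^{-1/4}\big)\le Ct^{-1/2}.
\]
On $A(x)\cap A(y)$ we have $S_{4t}(x),S_{4t}(y)\le12\eps t$. So by \eqref{e:distort}, up to time $4t$ the orbits of $x'$ and $y'$ stay within $e^{-8\eps t}$ of those of $x$ and $y$. Replacing $(x',y')$ by $(x,y)$ thus changes each of the two averages by at most $2e^{-\eps t}$. Now sum over $i\ge j$. With probability at least $0.8-Cn^{-1/2}>0$, the event $A(x)$ holds and
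\[
\sum_{i\ge j}|a_{n_i}f(x,y)-a_{n_{i+1}}f(x,y)|\le Cn^{-1/4}\le\tfrac14 .
\]

Lemma~\ref{l:average}, with $E=M\times M$, also shows that for almost every $(x,y)$ we have $a_{n_i}f(x,y)\to\bar f(x,y)$ almost surely. So for almost every $(x,y)\in U\times U$, some trajectory in $A(x)$ satisfies
\[
|a_nf(x,y)-\bar f(x,y)|\le\tfrac14 .
\]
Along this trajectory $S_{2n}(x)\le6\eps n$. By \eqref{e:distort}, $a_nf(x,y)=1$ if $\rho(x,y)>e^{-\eps n}$, and $a_nf(x,y)\le e^{-\eps n}$ if $\rho(x,y)<e^{-14\eps n}$. Hence, almost everywhere on $U\times U$, we have $\bar f\ge\frac34$ in the first case and $\bar f\le\frac12$ in the second.

The function $\bar f$ is invariant. So for each $\gamma$, the pairs violating the lemma form a null set. This set is open and $U\subset\supp m$, so it is empty.
\end{proof}

\subsection{From an open set to the whole manifold}

\begin{proof}[Proof of Proposition~\ref{p:compact}]
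Let $\Omega$ be the union of the sets $\Gamma U_{n_0}$ over all large $n_0$. It is open, invariant and contained in $\supp m$. By \eqref{e:full}, $\nu(\Omega)=1$ for every $\nu\in\cI$.

We claim that every $x\in\Omega$ has a neighbourhood $B$ on which $\Gamma$ is equicontinuous and for which $\overline{\Gamma B}\subset\Omega$. We may assume that $x\in U=U_{n_0}$. Choose $t<r_0$ so that the closed ball $B'$ of radius $3t$ about $x$ lies in $U$. By Lemma~\ref{l:pairs}, there is an open ball $B\subset B(x,t)$ about $x$ such that $\gamma B\cap U$ has diameter at most $t$ for every $\gamma$. If $\gamma B$ meets $B$, then $\gamma B\cap U\subset B(x,2t)$. Since $\gamma B$ is connected, it then lies in $B'$.

Since $m(B)>0$, there is a finite maximal family of pairwise disjoint translates $\gamma_1B,\dots,\gamma_lB$. For every $\gamma$, some $\gamma_i^{-1}\gamma B$ meets $B$, and so lies in $B'$. Hence $\Gamma B\subset\bigcup_i\gamma_iB'$. By Lemma~\ref{l:pairs}, the elements of $\Gamma$ that map $B$ into $B'$ are equicontinuous on $B$. This proves the claim.

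Suppose that $x\in\overline\Omega\setminus\Omega$. Then $x\in\supp m$, and we let $\nu_j\in\cI$ be the normalised restriction of $m$ to $\Gamma B(x,1/j)$. If $B$ is one of the neighbourhoods in the claim, then $\nu_j(B)=0$ for all large $j$. So any limit $\nu\in\cI$ of these measures has $\nu(\Omega)=0$, a contradiction.

As $M$ is connected, $\Omega=M$. Thus $\alpha(\Gamma)$ is an equicontinuous group, and its closure is compact by the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Proof of Propositions~\ref{p:flat} and \ref{p:smooth}: The new smooth structure}\label{s:flat}

Put $\bar\rho(x,y)=\|Jx-Jy\|$. This is a $K$-invariant distance that defines the topology of $M$. We write $\bar B(x,r)$ for its closed balls. The action of $\Gamma$ on $K$ by left translation is ergodic, so on $L^2(K)$ the projection $P$ is integration.

\subsection{Concentration of distances}
The next lemma is a version of the principle that a spectral gap implies exponential concentration \cite{GM}.

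\begin{lem}\label{l:moments}
For all $x\ne y$ and both choices of sign,
\[
\int_K\Big(\frac{|kx-ky|}{\bar\rho(x,y)}\Big)^{\pm8d}dk\le C .
\]
\end{lem}

\begin{proof}
The measure $m$ is $K$-invariant and has full support. As $t\to0$, its normalised restriction to $K\cdot B(z,t)$ converges to the invariant probability measure on $Kz$. So all orbit measures lie in $\cI$. The images of $\mu^{*n}$ in $K$ converge weakly to Haar measure. Hence
\[
\EE\,\varphi(s_{n+1},g_nz)\longrightarrow\iint\varphi(s,kz)\,d\mu(s)\,dk\le\eps ,
\]
uniformly in $z$ by equicontinuity. For large $n$ we get $\EE S_n(z)\le2\eps n$, and so $\PP(S_n(z)>10\eps n)\le\frac15$, for every $z\in M$.

Let $u(k)=\log\rho(kx,ky)$, and let $u_0$ be a median of $u$. By \eqref{e:distort}, $|u(g_nk)-u(k)|\le S_n(kx)$. Suppose that $n$ is large and that $E=\{u>u_0+10\eps n\}$ has measure at least $e^{-\kappa n}$. For $k$ uniform in $E$, the density of $g_nk$ is within $e^{-\kappa n/2}$ of $1$ in $L^2(K)$. So $u(g_nk)\le u_0$ with probability at least $\frac12-e^{-\kappa n/2}>\frac15$. But this event forces $S_n(kx)>10\eps n$, a contradiction. The lower tail is treated in the same way.

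Thus $\{|u-u_0|>10\eps n\}$ has measure at most $2e^{-100d\eps n}$ for large $n$. It follows that $\int_K e^{8d|u-u_0|}\,dk\le C$. Since $\rho$ is comparable to the Euclidean distance, $e^{u_0}$ is comparable to $\bar\rho(x,y)$, and the lemma follows.
\end{proof}

\subsection{Flatness}

\begin{lem}\label{l:onesided}
The set $J(\bar B(x,r))$ lies within $o(r)$ of an affine $d$-plane through $Jx$, uniformly in $x$.
\end{lem}

\begin{proof}
Take $r_j\to0$, $x_j\in M$ and $y_{j,0},\dots,y_{j,d}\in\bar B(x_j,r_j)$. Put $v_{j,i}=(Jy_{j,i}-Jx_j)/r_j$. We claim that, along a subsequence, $\|\sum_ic_iv_{j,i}\|\to0$ for some unit vector $c\in\R^{d+1}$.

Let $\lambda_j$ be the image of Haar measure under
\[
\Phi_j:K\to M\times(\R^{2d+1})^{d+1},\qquad \Phi_j(k)=(kx_j,v_{j,0}(k),\dots,v_{j,d}(k)).
\]
These measures are tight, so we may assume that $\lambda_j\to\lambda$. The limit is supported on tuples of tangent vectors. Extend $D\gamma$ to all tuples by first projecting to the tangent space. Since $\gamma$ is $C^1$, the distance between $\Phi_j(\gamma k)$ and $D\gamma\,\Phi_j(k)$ tends to $0$ in measure. So $\lambda$ is invariant under the derivative action.

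For a compactly supported continuous $f$, apply the spectral gap on $L^2(K)$ to $f\circ\Phi_j$ and let $j\to\infty$. We obtain
\[
\Big\|\pi(\mu)f-\int f\,d\lambda\Big\|_{L^2(\lambda)}\le e^{-\kappa}\|f\|_{L^2(\lambda)} .
\]
Hence $\lambda$ is ergodic; compare \cite{GW}. The space of linear relations among the $d+1$ tangent vectors is a non-zero subspace of $\R^{d+1}$, and it is an invariant function of the tuple. So it is almost everywhere constant. If $c$ is a unit vector in it, then $\sum_ic_iv_{j,i}\to0$ in measure. By Lemma~\ref{l:moments} the convergence holds in $L^2$. This proves the claim.

The claim shows that any $d+1$ vectors in $(J(\bar B(x,r))-Jx)/r$ span a parallelepiped of volume $o(1)$, uniformly in $x$. Choose these vectors successively, each as far as possible from the span of the previous ones. The successive distances are non-increasing, and their product is the volume. So the last distance is $o(1)$, as required.
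\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:flat}]
It remains to show that $J(M)$ nearly fills the plane of Lemma~\ref{l:onesided}. We do this by finding $k\in K$ that is nearly affine on $\bar B(x,r)$, using Kolmogorov's chaining argument. All estimates are uniform in $x$.

By Lemma~\ref{l:onesided} and a volume count in $\R^d$, every small ball $\bar B(z,t)$ is covered by at most $8^d$ balls of radius $t/2$ centred in it. Starting from $\bar B(x,r)$ and iterating, we get sets $\cN_i\subset\bar B(x,2r)$ of at most $8^{di}$ centres. Each $y\in\bar B(x,r)$ is the limit of a chain $y_i\in\cN_i$ with $\bar\rho(y,y_i)\le2^{-i}r$. There are at most $8^{d(i+1)}$ possible links $(y_i,y_{i+1})$, each of length at most $2^{-i}r$. Lemma~\ref{l:moments} gives
\begin{equation}\label{e:chain}
\Big\|\sup_{y\in\bar B(x,r)}|ky-ky_i|\Big\|_{L^{8d}(K)}\le C\sum_{l\ge i}2^{3l/8}2^{-l}r\le C2^{-5i/8}r .
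\end{equation}

Let $i\geq1$ and $\sigma=2^{-i/2}$. The supremum in \eqref{e:chain} exceeds $\sigma r$ on a set of measure at most $C2^{-di}$. By the negative moment in Lemma~\ref{l:moments}, outside a set of measure $C8^{di}\sigma^{8d}=C2^{-di}$ we have $|kz-kx|>2\sigma r$ for all $z\in\cN_i$ with $\bar\rho(x,z)\ge r/2$. Fix $i$, and hence $\sigma$, so that these two exceptional sets have total measure at most $\frac14$. For $k$ outside them, $|ky-kx|>\sigma r$ whenever $\bar\rho(x,y)=r$. Riemannian balls are connected, so for these $k$,
\begin{equation}\label{e:ball}
B(kx,\sigma r)\subset k\bar B(x,r).
\end{equation}

Put $v(y)=(Jy-Jx)/r$. Let $V\subset\cH$ be a $d$-dimensional subspace such that $v(\bar B(x,2r))$ lies within $\eta=o(1)$ of $V$. Let $\Pi$ be the orthogonal projection onto $V$. Evaluation at $k$ defines, for almost every $k$, a linear map $L_k:V\to\R^{2d+1}$, and $\int\|L_k\|^2dk\le d$. Comparing $y$ with $y_l$ and using \eqref{e:chain}, we get for every $l$
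\[
\Big\|\sup_{y\in\bar B(x,r)}|v(y)(k)-L_k\Pi v(y)|\Big\|_{L^2(K)}\le C2^{-5l/8}+8^{dl/2}\eta+\sqrt d\,2^{-l}.
\]
The right side is $o(1)$ if $l\to\infty$ slowly enough as $r\to0$. So we can choose one $k$ that satisfies \eqref{e:ball}, has $\|L_k\|\le2\sqrt d$, and for which this supremum is $o(1)$.

Let $L:V\to T_{kx}M$ be $L_k$ followed by the orthogonal projection. By \eqref{e:ball}, every tangent vector of length less than $\sigma$ is within $o(1)$ of $L\Pi v(y)$ for some $y\in\bar B(x,r)$. Since $\|\Pi v(y)\|\le1$, the image of the unit ball under $L$ is an ellipsoid that contains the ball of radius $\sigma/2$. Thus $\|L^{-1}\|\le2/\sigma$.

Now let $w\in V$ with $\|w\|<\sigma':=\sigma/(2\sqrt d)$. Then $|Lw|<\sigma$, so $Lw=L\Pi v(y)+o(1)$ for some $y$. Hence $w=v(y)+o(1)$. So $Jx+V$ has both required properties at radius $\sigma'r$. As $\sigma'$ is independent of $x$ and $r$, the proposition follows.
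\end{proof}

\subsection{Equivariant smoothing}
We follow Reifenberg's scheme \cite{Re}. To keep the symmetry, we define the approximating manifolds by means of a spectral projection, in the manner of \cite{FMN}.

\begin{proof}[Proof of Proposition~\ref{p:smooth}]
Let $r$ be small, and let $\{x_i\}$ be a maximal $r$-separated subset of $X$. By flatness, the balls $B(x_i,4r)$ have bounded overlap. So on the $2r$-neighbourhood of $X$ there is a smooth partition of unity $\psi_i$, subordinate to these balls, with $\|D^l\psi_i\|\le C_lr^{-l}$. Let $p_i$ be the orthogonal projection onto $A_{x_i,100r}$, and put
\[
c^0(z)=\sum_i\psi_i(z)p_i(z),\qquad c(z)=\int_Kk^{-1}c^0(kz)\,dk .
\]
The map $c$ is equivariant. It is smooth, because the derivatives of the integrand of each order are uniformly bounded.

Fix $x\in X$, and use the rescaled coordinate $(z-x)/r$. Let $\Pi$ be the orthogonal projection onto $A_{x,100r}$ in this coordinate. By two-sided flatness, each plane $A_{x_i,100r}$ with $\|x_i-x\|\le6r$ is $o(1)$-close to this plane in position and direction. The same holds for the translates of these data by any $k\in K$. Hence $c$ is $o(1)$-close to $\Pi$ in $C^3$ on $B(0,2)$.

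Let $Q(z)$ be the Riesz projection of $Dc(z)$ for the part of its spectrum in the disc of radius $\frac12$ about $0$. It is smooth and equivariant, and it is $o(1)$-close to $1-\Pi$ in $C^2$. Define the invariant set
\[
N_r=\{z:\dist(z,X)<r,\ Q(z)(z-c(z))=0\}.
\]
The operator $1-\Pi$ is injective on the range of $Q(z)$. So near $x$ the defining equation is equivalent to
\[
(1-\Pi)Q(z)(z-c(z))=0 .
\]
The left side is $o(1)$-close in $C^2$ to $(1-\Pi)z$. By the implicit function theorem, its zero set in $B(0,\frac32)$ is the graph over a domain in the plane of a smooth map with $C^2$ norm $o(1)$. Thus $N_r$ is a compact smooth $d$-manifold, at Hausdorff distance $o(r)$ from $X$.

Near each $x\in X$, both $N_r$ and $N_{r/2}$ are such graphs over the same plane. So the nearest point projection $N_r\to N_{r/2}$ is well defined and equivariant. It moves points by $o(r)$, and in the graph coordinates it is $o(1)$-close to the identity in $C^1$. It is therefore onto, and it changes all distances by a factor $1+o(1)$. For pairs closer than $r/10$ this follows from the graph coordinates, and for other pairs from the bound on the displacement.

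Fix $r$ so small that, for every $j\ge0$, the projection $N_{2^{-j}r}\to N_{2^{-j-1}r}$ moves points by at most $2^{-j}r$ and multiplies distances by at least $\frac34$. The compositions converge uniformly to an equivariant continuous surjection $h:N_r\to X$. For all $j$,
\[
\|h(z)-h(z')\|\ge(\tfrac34)^j\|z-z'\|-4\cdot2^{-j}r .
\]
If $z\ne z'$, the right side is positive for large $j$. So $h$ is injective, and hence a homeomorphism.
\end{proof}

\end{document}
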